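\documentclass[twoside,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\M}{\mathfrak{M}}
\newcommand{\ZZ}{{\mathbb Z}}
\newcommand{\QQ}{{\mathbb Q}}
\newcommand{\RR}{{\mathbb R}}
\newcommand{\FF}{{\mathbb F}}
\newcommand{\Gr}{\operatorname{Gr}}
\newcommand{\GW}{\operatorname{GW}}
\newcommand{\Nil}{\mathrm{Nil}}
\newcommand{\Sol}{\mathrm{Sol}}
\newcommand{\Pin}{\mathrm{Pin}}

\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{quest}{Question}

\begin{document}

\title[Symplectic 4-manifolds with solvable fundamental group]{On the smallest symplectic 4-manifolds with solvable fundamental group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a closed aspherical symplectic 4-manifold with virtually solvable fundamental group has torsion canonical class. In particular every symplectic homotopy 4-torus, whatever its smooth structure, has $c_1=0$. The proof rests on a Hecke relation among the Gromov--Taubes invariants of finite covers. These manifolds minimize the Euler characteristic for their fundamental group. For infinitely many free abelian groups of higher rank we construct infinitely many homotopy types of minimizers with the same intersection form, which disproves a conjecture of Baldridge and Kirk.
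\end{abstract}

\maketitle

\section{Introduction}

Given a finitely presented group $G$, write $\M(G)$ for the class of closed symplectic 4-manifolds with that fundamental group. It is nonempty by a theorem of Gompf \cite{Go2}. Baldridge and Kirk \cite{BK} asked how small the Euler characteristic $\chi$ can be on $\M(G)$, and how special the minimizers are. They conjectured that a minimizer is determined up to diffeomorphism by $G$ and its intersection form.

A basic test case is $G=\ZZ^4$. Here the minimum is $0$ and every minimizer is homeomorphic to $T^4$, so the conjecture says that no exotic 4-torus is symplectic. Symplectic manifolds are usually recognized as exotic through their canonical class $K$. For example, knot surgery \cite{FS} produces infinitely many symplectic manifolds which are homeomorphic to the K3 surface and have $K\ne0$. Our main result is that nothing of the kind happens for the torus, or for any other solvmanifold.

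\medskip

\noindent{\bf Theorem \ref{main}.} {\em Let $M$ be a closed aspherical symplectic 4-manifold whose fundamental group is virtually solvable. Then the canonical class of $M$ is torsion.}

\medskip

No assumption is made on the smooth structure. Thus if $G$ is the fundamental group of an orientable $T^2$-bundle over $T^2$, every minimizer in $\M(G)$ has Kodaira dimension zero (Corollary \ref{minimizers}). The theorem cannot be deduced from the cohomology ring of $M$ alone: surgery on $T^4$ using a nontrivial fibered knot preserves that ring and makes $K$ non-torsion.

For free abelian groups of larger rank the conjecture is false. Let $S_g$ denote the second symmetric product of a surface of genus $g$. It minimizes $\chi$ on $\M(\ZZ^{2g})$ when $g\not\equiv2\pmod 4$ \cite[Corollary 17]{BK}.

\medskip

\noindent{\bf Theorem \ref{many}.} {\em Let $g\ge4$ and $g\not\equiv2\pmod4$. There are infinitely many minimizers of $\chi$ on $\M(\ZZ^{2g})$ which have the intersection form of $S_g$ and are pairwise not homotopy equivalent.}

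\medskip

The idea behind Theorem \ref{main} is as follows. If $K$ is not torsion, then counting pseudoholomorphic tori gives a polynomial $P(t)$ of positive degree. We show that, far enough up a suitable tower of covers, passing to a further cover raises the roots of $P$ to a power. For the product of a circle and a 3-manifold this is the familiar behavior of the Alexander polynomial. Here there is no 3-manifold, and we derive it from a relation involving all sublattices of prime index in $\ZZ^2$. It follows that $P(1)$ is even for some cover, whereas the topology of the cover forces $P(1)$ to be odd.

The closest earlier result is due to Ruberman and Strle \cite{RS}, who computed modulo 2 the Seiberg--Witten invariant of the spin structure on a homology torus. Their theorem shows that $0$ is a basic class of a homotopy torus, but does not exclude other basic classes. Parity arguments of this type were developed further by Bauer \cite{Bau}, Li \cite{Li} and Baraglia \cite{Bar}. Friedl and Vidussi \cite{FV2} studied the converse problem of finding the fundamental groups allowed by a vanishing canonical class, and the strategy of imposing Taubes' constraints on all finite covers is central to their work on $S^1\times N^3$ \cite{FV1}. For manifolds that are smoothly fibered, the relation between Kodaira dimension and finite covers was studied by Baykur \cite{Bay}. Our counts of tori rely on Taubes \cite{T1,T2} and on Ionel and Parker \cite{IP}. For later bounds on the minimum of $\chi$ itself see \cite{BK2,Kot}.

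\medskip

Section 2 is purely algebraic and contains the relation among lattices. Section 3 connects it with the invariants of finite covers and establishes the parity statement. In Section 4 we prove Theorem \ref{main}, one class of groups at a time, and obtain a partial result for $\ZZ^2$. The examples of Theorem \ref{many} are built in Section 5, and the last section lists what remains open.

\section{Some products indexed by lattices}

By a {\em lattice} we mean a subgroup of finite index in $\ZZ^2$. Let $c$ be any function from lattices to the integers. For each lattice $\Gamma$ put
\begin{equation}\label{product}
P_\Gamma(t)=\prod_L\big(1-t^{[\Gamma:\Gamma\cap L]}\big)^{c(L)\,[\ZZ^2:\Gamma+L]}\ \in\ 1+t\ZZ[[t]],
\end{equation}
where $L$ runs over all lattices. For a positive integer $n$ and a prime $p$, write $P_n=P_{n\ZZ^2}$, and let $H_{n,p}$ be the product of the $P_\Lambda$ over the $p+1$ lattices $\Lambda$ of index $p$ in $n\ZZ^2$.

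For a series $P$ with constant term 1, define $P^{(q)}$ by $P^{(q)}(t^q)=\prod_{\zeta^q=1}P(\zeta t)$. If $P=\prod(1-\alpha_it)$ is a polynomial, then $P^{(q)}=\prod(1-\alpha_i^qt)$.

\begin{lem}\label{hecke}
Let $R=P_{np}/P_n^{(p)}$. Then
\begin{equation}\label{relation}
H_{n,p}(t)=P_n(t)^p\,P_n^{(p)}(t)\,R(t^p).
\end{equation}
Moreover, if $p^k$ divides $n$, then $R$ is a $p^{2k}$-th power in $1+t\ZZ[[t]]$.
\end{lem}

\begin{proof}
Both claims can be checked for one $L$ at a time. Put $\Gamma=n\ZZ^2$, $L_0=L\cap\Gamma$ and $e=[\Gamma:L_0]$. For $\Gamma'\subset\Gamma$ we have $\Gamma'\cap L=\Gamma'\cap L_0$ and
$$[\ZZ^2:\Gamma'+L]=[\ZZ^2:\Gamma+L]\,[\Gamma:\Gamma'+L_0].$$
Let $r$ be the dimension of the image of $L_0$ in $\Gamma/p\Gamma$. The factors contributed by $L$ are the entries of the following table, raised to the power $c(L)[\ZZ^2:\Gamma+L]$.
$$
\renewcommand{\arraystretch}{1.3}
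\begin{array}{c|cccc}
r&P_n&P_n^{(p)}&P_{np}&H_{n,p}\\ \hline
2&1-t^e&1-t^e&1-t^e&(1-t^e)^{p+1}\\
1&1-t^e&(1-t^{e/p})^p&(1-t^{e/p})^p&(1-t^{e/p})^p(1-t^e)^p\\
0&1-t^e&(1-t^{e/p})^p&(1-t^{e/p^2})^{p^2}&(1-t^{e/p})^{p(p+1)}
\end{array}
$$
Each row satisfies (\ref{relation}), and only the last contributes to $R$.

In the last row $L\cap n\ZZ^2\subset pn\ZZ^2$. If $v\in L\cap p^j\ZZ^2$ and $j<k$, then $(n/p^j)v\in L\cap n\ZZ^2$, so $v\in p^{j+1}\ZZ^2$. By induction $L\subset p^k\ZZ^2$. Hence $p^{2k}$ divides $[\ZZ^2:\Gamma+L]$.
\end{proof}

Call an integer polynomial {\em monic} if its leading coefficient is $\pm1$. We say that $c$ has {\em degree $m$ up to level $d$} if
\begin{enumerate}
\item $P_n$ is a monic polynomial of degree $m$ whenever $n$ divides $d$, and
\item $H_{n,p}$ is a polynomial whenever $np$ divides $d$.
\end{enumerate}

\begin{thm}\label{norm}
For each $m$ there is a positive integer $n_0$, depending only on $m$, with the following property. If $c$ has degree $m$ up to level $qn_0$, then $P_{qn_0}=P_{n_0}^{(q)}$.
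\end{thm}

\begin{proof}
Call a triple $(c,n,p)$ {\em bad} if $c$ has degree $m$ up to level $np$ and $P_{np}\ne P_n^{(p)}$. We will bound both $p$ and the exponent of $p$ in $n$ over all bad triples. We can then choose $n_0$ so that no bad triple has $n$ divisible by $n_0$. The theorem follows by introducing the prime factors of $q$ one at a time.

For a bad triple, $R$ is the quotient of two different polynomials of degree $m$ with constant term 1, so it has a pole $z\ne0,\infty$. Since $H_{n,p}$ is a polynomial, (\ref{relation}) shows that every $p$-th root of $z$ is a root of $P_nP_n^{(p)}$. Therefore $p\le2m$, and
\begin{equation}\label{ratio}
\text{two roots of $P_nP_n^{(p)}$ have a ratio of multiplicative order $p$.}
\end{equation}

Now fix $p$, and suppose that there is a sequence of bad triples in which the exponent of $p$ in $n$ tends to infinity. Pass to a subsequence so that, for each $i\ge0$, the polynomials $P_{n/p^i}$ converge $p$-adically to a polynomial $Q_i$ over the $p$-adic integers. It has degree $m$, constant term 1 and leading coefficient $\pm1$.

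As $k\to\infty$, each nonconstant coefficient of a $p^{2k}$-th power in $1+t\ZZ[[t]]$ tends to zero $p$-adically, uniformly in the series. So Lemma \ref{hecke} gives $Q_i=Q_{i+1}^{(p)}$. Since $\QQ_p$ has only finitely many extensions of degree at most $m$, the roots of all the $Q_i$ are units in a single finite extension. Each root of $Q_0$ is a $p^i$-th power of a unit in this field for every $i$, and is therefore a root of unity of order prime to $p$. The same is then true of the roots of $Q_0^{(p)}$.

On the other hand, (\ref{ratio}) is the vanishing of a resultant, so it passes to the limit $Q_0Q_0^{(p)}$. This is a contradiction.
\end{proof}

\begin{cor}\label{even}
For each $m\ge1$ there is an integer $d=d(m)$ such that $P_d(1)$ is even whenever $c$ has degree $m$ up to level $d$.
\end{cor}

\begin{proof}
Take $d=qn_0$ with $q=\prod_{j=1}^m(2^j-1)$. Modulo 2, the $m$ roots of $P_{n_0}$ are nonzero elements of fields $\FF_{2^j}$ with $j\le m$, so their $q$-th powers equal 1. Hence $P_d\equiv(1-t)^m\pmod2$.
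\end{proof}

\section{Counting tori in finite covers}

Let $(M,\omega)$ be a closed minimal symplectic 4-manifold. We identify $K$ with its Poincar\'e dual. For $A\in H_2(M;\ZZ)$ let $\Gr(A)=\Gr_M(A)$ be Taubes' Gromov invariant. It equals the Seiberg--Witten invariant of the canonical spin$^c$ structure twisted by $A$, taken in the chamber determined by $\omega$ when $b^+=1$ \cite{T2,LL2}. Conjugation of spin$^c$ structures corresponds to $A\mapsto K-A$.

For a compatible almost complex structure $J$, a {\em $J$-cycle} is a finite sum of irreducible $J$-holomorphic curves with positive multiplicities. We will use the following known facts.

\begin{enumerate}
\item[(A)] $\Gr(0)=1$. If $\Gr(A)\ne0$, then $A$ is represented by a $J$-cycle for every compatible $J$ \cite{T2}.

\item[(B)] If $b^+>1$, then $\Gr(K-A)=\pm\Gr(A)$. If $b_1=b_2=2$, $b^+=1$ and $A^2=K\cdot A$, then
$$\Gr(A)-\Gr(K-A)=\pm\tfrac12\langle a\cup b,\,2A-K\rangle,$$
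where $a,b$ is a basis of $H^1(M;\ZZ)$ and the sign does not depend on $A$. This is the wall crossing formula \cite{LL1}.

\item[(C)] For generic $J$, all simple curves are regular, and so are all unbranched covers of embedded tori of square zero \cite{T1,We}. Let $C$ be such a torus. Twisting its normal operator by a character $\psi:\pi_1(C)\to\{\pm1\}$ gives an invertible operator, whose mod 2 spectral flow to a complex linear one defines a sign $\epsilon_\psi$. The cover associated to $\Lambda\subset\pi_1(C)$ counts with sign $\epsilon(\Lambda)=\prod_{\psi|\Lambda=1}\epsilon_\psi$ \cite{T1,IP}.

\item[(D)] Put $\ell(t)=\sum_{k\ge1}\mu(k)t^k$, where $\mu$ is the M\"obius function. If $M$ is not rational or ruled and $A^2=K\cdot A=0$, then $\Gr(A)$ is the coefficient of $t^A$ in
$$\exp\Big(\sum_B\GW_1(B)\,\ell(t^B)\Big).$$
Here $B$ runs over the nonzero classes with $B^2=K\cdot B=0$, and $\GW_1$ is the genus one Gromov--Witten invariant \cite{IP}.
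\end{enumerate}

Let $I\subset H_2(M;\QQ)$ be a subspace containing $K$. Call the pair $(J,I)$ {\em admissible} if there are no nonconstant $J$-holomorphic spheres, and if the components of every $J$-cycle with class in $I$ are disjoint embedded tori of square zero, have their classes in $I$, and have only regular unbranched covers. We refer to these as the {\em tori of $(J,I)$}. By Gromov compactness only finitely many have area below a given bound. If $\pi:N\to M$ is a finite cover, then $(\pi^*J,\pi_*^{-1}I)$ is again admissible.

\begin{lem}\label{admissible}
Suppose that $K^2=0$, and that $J$ is generic and admits no nonconstant holomorphic spheres.
\begin{enumerate}
\item If $b^+>1$, then $(J,I)$ is admissible for some totally isotropic $I$.
\item If $b^+=b^-=1$, then $(J,I)$ is admissible for every isotropic line $I$ containing $K$.
\end{enumerate}
\end{lem}

\begin{proof}
An irreducible curve $C$ of geometric genus $g\ge1$ has nonnegative index, so $K\cdot C\le g-1$. The adjunction formula gives $C^2+K\cdot C\ge2g-2$, with equality exactly when $C$ is embedded. Hence $C^2\ge0$, and $C^2=0$ only for an embedded torus. By positivity of intersections, a $J$-cycle of square zero is supported on disjoint embedded tori of square zero. In case (2) their classes are proportional, which proves the claim.

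In case (1), $K$ is represented by a $J$-cycle by (A) and (B). Enlarge its set of components to a maximal family of disjoint embedded $J$-holomorphic tori of square zero, and let $I$ be the span of the family. A $J$-cycle with class in $I$ has square zero and has intersection number zero with each member of the family. By maximality its components belong to the family.
\end{proof}

The next proposition explains where the products (\ref{product}) come from.

\begin{prop}\label{covers}
Let $(J,I)$ be admissible, and let $h\in H^2(M;\QQ)$ restrict on $I$ to a positive multiple of $[\omega]$. Suppose that, for each torus $C$ of $(J,I)$, the group $\pi_1(C)$ has been identified with a lattice $L_C$ of index $h(C)$. Then there is a function $c$ with the following property.

Let $\pi:N\to M$ be a finite cover, and let $\Gamma_1,\dots,\Gamma_e$ be lattices of the same index $i$. Assume that for every $C$ the monodromy action of $L_C$ on a fiber of $\pi$ is isomorphic to its action by translation on $\coprod_j\ZZ^2/\Gamma_j$. Then
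\begin{equation}\label{series}
\sum_{\pi_*A\in I}\Gr_N(A)\,t^{h(\pi_*A)/i}=\prod_{j=1}^eP_{\Gamma_j}(t).
\end{equation}
\end{prop}

\begin{proof}
A class with nonzero $\Gr_N$ or $\GW_1$ is represented by a $\pi^*J$-cycle. By admissibility, the classes $A$ contributing to (\ref{series}) satisfy $A^2=K_N\cdot A=0$, and the classes $B$ contributing to them in (D) satisfy $\pi_*B\in I$. So the logarithm of the left side is
$$\sum_{\pi_*B\in I}\GW_1(B)\,\ell\big(t^{h(\pi_*B)/i}\big).$$

Since there are no holomorphic spheres, the stable genus one maps in these classes are the lifts to $N$ of unbranched covers of the tori $C$. They are regular, so $\pi^*J$ can be used to compute $\GW_1$. The cover of $C$ associated to $\Lambda\subset L_C$ has $[L_C:\Lambda]$ automorphisms, and $h$ takes the value $[\ZZ^2:\Lambda]$ on it. It has $i$ lifts to $N$ for each $j$ with $\Lambda\subset\Gamma_j$. The logarithm is therefore the sum over $\Gamma=\Gamma_1,\dots,\Gamma_e$ of
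\begin{equation}\label{logsum}
\sum_C\ \sum_{\Lambda\subset L_C\cap\Gamma}\frac{\epsilon(\Lambda)}{[L_C:\Lambda]}\,[\ZZ^2:\Gamma]\ \ell\big(t^{[\Gamma:\Lambda]}\big).
\end{equation}

Let $1_L(\Lambda)$ be 1 if $\Lambda\subset L$ and 0 otherwise. By (C), $\epsilon=\pm\prod(1-2\cdot1_{\ker\psi})$, the product being taken over the nontrivial $\psi$ with $\epsilon_\psi=-1$. Expand this product. A term involving $r$ characters is $\pm2^r\,1_L$, where $[L_C:L]$ divides $2^r$. Thus $\epsilon(\Lambda)/[L_C:\Lambda]$ is an integer combination of the functions $1_L(\Lambda)/[L:\Lambda]$ with $2L_C\subset L\subset L_C$. Define $-c(L)$ to be the total coefficient of $L$ over all $C$. Only finitely many $C$ contribute to it.

The number of subgroups of index $k$ in $\ZZ^2$ is the sum of the divisors of $k$. M\"obius inversion then gives $\sum_{\Lambda\subset L}[L:\Lambda]^{-1}\ell(t^{[L:\Lambda]})=-\log(1-t)$ for any lattice $L$. Applying this to $L\cap\Gamma$, and using $[L:L\cap\Gamma]=[\Gamma+L:\Gamma]$, we obtain
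$$\sum_{\Lambda\subset L\cap\Gamma}\frac{[\ZZ^2:\Gamma]}{[L:\Lambda]}\,\ell\big(t^{[\Gamma:\Lambda]}\big)=-[\ZZ^2:\Gamma+L]\,\log\big(1-t^{[\Gamma:\Gamma\cap L]}\big).$$
Hence (\ref{logsum}) equals $\log P_\Gamma$.
\end{proof}

We also need the parity of the value of (\ref{series}) at $t=1$. For a homotopy torus the next statement is a case of the theorem of \cite{RS}. The method is the $\Pin(2)$ argument found in \cite{RS,Li,Bar}, which we include for completeness.

\begin{prop}\label{parity}
Let $N$ be a closed symplectic 4-manifold homeomorphic to the quotient $N_0$ of $\RR^4$, $\Nil^3\times\RR$, $\Nil^4$ or $\Sol^3\times\RR$ by a discrete subgroup. Then $\sum_{2A=K}\Gr_N(A)$ is odd.
\end{prop}

\begin{proof}
This is the sum of the Seiberg--Witten invariants of those spin$^c$ structures which come from spin structures. Each of the four Lie groups has left invariant symplectic forms inducing either orientation. Such a form has $K=0$ on $N_0$, so by (A) the corresponding sum for $N_0$ is 1. It remains to compare the two sums modulo 2.

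Fix a spin structure on $N$ or $N_0$. A finite dimensional approximation of the monopole map \cite{BF} is a $\Pin(2)$-equivariant fiberwise map over the Picard torus,
$$f:V\oplus U\longrightarrow W\oplus U\oplus H^+ .$$
Here $V$ and $W$ are complex bundles on which $S^1$ acts by scalars, and $V-W$ is the equivariant index of the family of Dirac operators. The bundles $U$ and $H^+$ are trivial and real, with $S^1$ acting trivially and $j$ acting by $-1$. The map $f$ restricts to the inclusion on $U$, and has no zeros on the boundary $S$ of a large disk bundle $D$. The Seiberg--Witten invariant counts the $S^1$-orbits in $D\cap f^{-1}(\eta)$, for a small nonzero $\eta\in H^+$, after a small perturbation. Its parity is the same for $\eta$ and $-\eta$, by symmetry under $j$.

Let $f_0,f_1$ be two such maps between the same bundles, and join them by the linear homotopy $f_s$. The group $\Pin(2)$ acts freely outside $U$, and $f_s$ has no zeros on $S\cap U$. So after an equivariant perturbation the zeros of the homotopy on $S\times[0,1]$ are transverse, and form finitely many free $\Pin(2)$-orbits. This is an even number of $S^1$-orbits, and the number is unchanged if $0$ is replaced by a small $\eta$. The solutions of $f_s=\eta$ in $D\times[0,1]$ avoid $U$, and generically their quotient by $S^1$ is a compact 1-manifold. Counting its boundary points shows that $f_0$ and $f_1$ give the same invariant modulo 2.

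Suspending $f$ does not change the invariant, so its parity depends only on $b^+$ and on the equivariant index $V-W$. The index is an invariant of the spin bordism class of the Albanese map, and so is unchanged by connected sum with $S^2\times S^2$. By \cite{Go1}, $N$ and $N_0$ become diffeomorphic after finitely many such sums. The diffeomorphism matches their spin structures, the associated spin$^c$ structures, and the indices.
\end{proof}

\section{The canonical class for specific classes of groups}

We can now prove the main result.

\begin{thm}\label{main}
Let $M$ be a closed aspherical symplectic 4-manifold whose fundamental group is virtually solvable. Then the canonical class of $M$ is torsion.
\end{thm}

We begin with some reductions. A solvable Poincar\'e duality group is polycyclic \cite{Bie}, and a closed aspherical 4-manifold with virtually polycyclic fundamental group is homeomorphic to an infrasolvmanifold; see \cite[\S11.5]{FQ} and \cite[Chapters 6--8]{Hil}. In particular $\chi=\sigma=K^2=0$. Orientable manifolds with the geometries $\Sol^4_0$, $\Sol^4_1$ and $\Sol^4_{m,n}$ ($m\ne n$) have $b_2=0$, so they do not occur.

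The conclusion can be checked in a finite cover. We may therefore assume that $G=\pi_1(M)$ is a discrete cocompact subgroup of $\RR^4$, $\Nil^3\times\RR$ or $\Nil^4$, or else that
\begin{equation}\label{sol}
G=(\ZZ^2\rtimes_\Phi\ZZ)\times\ZZ,\qquad \Phi\in SL_2(\ZZ),\quad \operatorname{tr}\Phi>2 .
\end{equation}
Every finite cover of $M$ then has the same rational cohomology as $M$ and satisfies the hypothesis of Proposition \ref{parity}. After a small deformation we may also assume that $[\omega]$ is rational.

Suppose from now on that $K$ is not torsion. Fix an admissible pair $(J,I)$ from Lemma \ref{admissible}, with $I=\QQ K$ if $b^+=1$.

The following observation will be used twice. Suppose that $\Gr_N(K_N-A)=\pm\Gr_N(A)$ for all the classes in the sum (\ref{series}). By (A), a nonzero class which contributes to the sum has positive exponent. Hence:

\medskip

\noindent $(*)$ {\em The series (\ref{series}) is a monic polynomial of degree $h(\pi_*K_N)/i>0$, and its value at $t=1$ is odd.}

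\medskip

\noindent The last assertion follows from Proposition \ref{parity}, since the classes with $2A\ne K_N$ cancel in pairs modulo 2.

\subsection{Nilpotent groups}

By \cite{No} the cohomology of $M$ is computed by left invariant forms. There is a rational basis $x,y,z,w$ of invariant 1-forms, with $x$ and $y$ closed, as follows. We omit wedge signs.
$$
\renewcommand{\arraystretch}{1.2}
\begin{array}{c|ccl}
&dz&dw&\text{basis of }H^2\\ \hline
\RR^4&0&0&xy,\ xz,\ xw,\ yz,\ yw,\ zw\\
\Nil^3\times\RR&xy&0&xz,\ xw,\ yz,\ yw\\
\Nil^4&xy&xz&xw,\ yz
\end{array}
$$
In the first two cases $b^+>1$, and in the third the cup product on $H^1$ vanishes rationally. So by (B), the symmetry needed for $(*)$ holds in every finite cover.

In each case a rational class of square zero is the product of a closed rational 1-form with another 1-form. Indeed, in the first row it is a decomposable 2-form, in the second it is a tensor of rank one in $\langle x,y\rangle\otimes\langle z,w\rangle$, and in the third it is a multiple of $xw$ or of $yz$.

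Since $I$ is totally isotropic, there is a totally isotropic subspace dual to it. So we can choose a rational class $h$ with $h^2=0$ and $h|_I=[\omega]|_I$. By the previous paragraph, $h$ vanishes on the kernel $F$ of some epimorphism $\phi:G\to\ZZ$. Write $G=F\rtimes\langle\gamma\rangle$. In the Wang sequence, $h$ is the coboundary of a class $\beta\in H^1(F;\QQ)$. Rescale $h$ by a positive number so that $\beta$ is an epimorphism $F\to\ZZ$. Then $m=h(K)$ is a positive integer, because $K$ is represented by a nonzero $J$-cycle.

Consider a map of a torus into $M$. Choose generators of its fundamental group whose images $g_1,g_2$ satisfy $g_2\in F$ and $a=\phi(g_1)\ge0$. The value of $h$ on the torus is $\pm\sum_{j=0}^{a-1}\beta(\gamma^jg_2\gamma^{-j})$. If $a>0$, then $\gamma^a$ fixes the class of $g_2$ in $H_1(F;\QQ)$, because $g_1$ and $g_2$ commute. Since $\gamma$ acts unipotently, $\gamma$ fixes this class too. So the value of $h$ is
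\begin{equation}\label{det}
\pm\,\phi(g_1)\,\beta(g_2).
\end{equation}

Let $d=d(m)$ be given by Corollary \ref{even}. Choose $k\ge1$ so that $\gamma^k$ acts trivially on $H^1(F;\ZZ/d)$, and let $M'$ be the cover with fundamental group $G'=F\rtimes\langle\gamma^k\rangle$. Let $h'$ be the pullback of $h/k$, so that $h'(K_{M'})=m$. The reduction of $\beta$ modulo $d$ extends to $G'$, and together with $\phi/k$ it gives an epimorphism
$$\rho:G'\longrightarrow(\ZZ/d)^2 .$$

For each torus $C$ of the admissible pair on $M'$, take $g_1,g_2$ as above. Lift the restriction of $\rho$ to a homomorphism $\pi_1(C)\to\ZZ^2$ of the form
$$g_1\mapsto(\phi(g_1)/k,\ *),\qquad g_2\mapsto(0,\ \beta(g_2)).$$
By (\ref{det}), this identifies $\pi_1(C)$ with a lattice of index $h'(C)$.

Now apply Proposition \ref{covers} to $M'$ and $h'$. For each $\Gamma\supset d\ZZ^2$, the series $P_\Gamma$ is the series (\ref{series}) of the cover of $M'$ with fundamental group $\rho^{-1}(\Gamma/d\ZZ^2)$. This cover has degree $[\ZZ^2:\Gamma]$. So by $(*)$, $P_\Gamma$ is a monic polynomial of degree $m$ and $P_\Gamma(1)$ is odd. Thus $c$ has degree $m$ up to level $d$ while $P_d(1)$ is odd, contradicting Corollary \ref{even}. This proves Theorem \ref{main} for nilpotent groups, and in particular for homotopy tori.

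\subsection{Groups which map onto $\ZZ^2$}

When the wall crossing term in (B) is not zero, we get a formula for the canonical class in terms of the fundamental group. In this subsection $M$ need not be aspherical, and its fundamental group need not be solvable.

Given an epimorphism $\rho:\pi_1(M)\to\ZZ^2$, let $M_\Gamma$ be the cover with fundamental group $\rho^{-1}(\Gamma)$. Let $\tau_n$ be the order of the torsion subgroup of $H_1(M_{n\ZZ^2};\ZZ)$, and let $h$ be the pullback of a generator of $H^2(\ZZ^2;\ZZ)$. We write $v_p$ for the $p$-adic valuation.

\begin{thm}\label{growth}
Let $M$ be a closed symplectic 4-manifold with $\chi(M)=0$ and $\omega(K)\ge0$. Suppose that $b_1(M_\Gamma)=2$ for every lattice $\Gamma$, and that some $T\in H_2(M;\ZZ)$ satisfies
$$T^2=K\cdot T=0,\qquad h(T)=1,\qquad \omega(T)>0 .$$
Then $K=mT$ modulo torsion, where $m\ge0$, and for every prime $p$ and all sufficiently divisible $n$,
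$$m+2=v_p(\tau_{pn}/\tau_n).$$
\end{thm}

\begin{proof}
We have $b_2=2$, and $T$ and the dual of $h$ form a hyperbolic pair. Hence the intersection form is even, $b^+=1$, and $K=mT$ modulo torsion with $m\ge0$.

Take $J$ generic. A simple holomorphic sphere $C$ would have $K\cdot C<0$, and hence $C^2\ge0$ by adjunction and evenness. This is impossible, because $K$ and $C$ would both lie in the closure of the forward cone. So $(J,\QQ T)$ is admissible by Lemma \ref{admissible}. Apply Proposition \ref{covers}, using $\rho$ to identify each $\pi_1(C)$ with a lattice. Then $P_\Gamma=\sum a_jt^j$ is the series (\ref{series}) of $M_\Gamma$.

Let $\tau$ be the order of the torsion subgroup of $H_1(M_\Gamma;\ZZ)$, which is also that of $H_2(M_\Gamma;\ZZ)$. The transfer of $T$ has exponent 1 in (\ref{series}), so each integer $j$ is the exponent of exactly $\tau$ classes. Summing the wall crossing formula over them gives
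$$a_j-a_{m-j}=\pm\,\tau\,(j-m/2),$$
while $a_0=1$ and $a_j=0$ for $j<0$. Taking second differences, we find that $\Delta_\Gamma=(1-t)^2P_\Gamma$ is a monic polynomial of degree $m+2$. Taking first differences for large $j$, we find that $\Delta_\Gamma(1)=\pm\tau$.

The $\Delta_\Gamma$ again have the form (\ref{product}): just add 2 to $c(\ZZ^2)$. By Theorem \ref{norm} there are algebraic units $\alpha_1,\dots,\alpha_{m+2}$ such that
$$\tau_{qn_0}=\pm\prod_i(1-\alpha_i^q)\qquad\text{for all }q\ge1 .$$
No $\alpha_i$ is a root of unity, since the left side is never zero. For sufficiently divisible $q$ each $\alpha_i^q$ is $p$-adically close to 1, and then $v_p(1-\alpha_i^{pq})=v_p(1-\alpha_i^q)+1$. The formula follows.
\end{proof}

\begin{cor}\label{z2}
Let $M$ minimize $\chi$ on $\M(\ZZ^2)$. Then either $M$ is diffeomorphic to an $S^2$-bundle over $T^2$, or $K$ is a nonzero class in the image of the Hurewicz map.
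\end{cor}

\begin{proof}
By Hopf's exact sequence, $h:H_2(M;\ZZ)\to\ZZ$ is onto and its kernel is the image of the Hurewicz map. Since $h^2=0$ we have $b_2\ge2$, and comparison with $S^2\times T^2$ gives $b_2=2$ and $\chi=\sigma=K^2=0$. The kernel of $h$ is generated by the dual $S$ of $h$. If $\omega(K)<0$, then $M$ is ruled by Liu's theorem \cite{Liu}.

Suppose that $\omega(K)\ge0$ and that $K$ is not a nonzero multiple of $S$. Since $w_2(S)=0$, the class $w_2$ is zero or the reduction of $h$. It therefore vanishes in a double cover, to which we pass. The form is now even, so $S$ has a hyperbolic partner $T$, and $K$ is a multiple of $T$. After adjusting the signs of $h$ and $T$, Theorem \ref{growth} applies. All the $\tau_n$ equal 1, so it gives $m=-2$, a contradiction.
\end{proof}

\subsection{The remaining solvable groups}

We return to the proof of Theorem \ref{main}, with $G$ as in (\ref{sol}). Let $\gamma$ generate the factor acting by $\Phi$, and let $s$ generate the central factor. Then $H_2(M;\QQ)$ is a hyperbolic plane. Its isotropic lines are spanned by the class $T$ carried by $\langle\gamma,s\rangle$ and the class $S$ carried by the normal subgroup $\ZZ^2$. Since $K^2=0$, the class $K$ spans one of these lines.

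Suppose first that $K\in\QQ T$. As $M$ is not rational or ruled, $\omega(K)\ge0$ by \cite{Liu}. Apply Theorem \ref{growth} to the projection $G\to\langle\gamma,s\rangle$. Here
$$\tau_n=|\det(\Phi^n-1)|=|(1-\lambda^n)(1-\lambda^{-n})|,$$
where $\lambda^{\pm1}$ are the eigenvalues of $\Phi$. So $v_p(\tau_{pn}/\tau_n)=2$ for sufficiently divisible $n$. Thus $m=0$ and $K$ is torsion, a contradiction.

Suppose finally that $I=\QQ K=\QQ S$. The product of two classes in $H^1$ vanishes on $S$, so by (B) the symmetry needed for $(*)$ holds in every finite cover. Choose an integral class $h$ with $h(S)=\pm1$, of the same sign as $\omega(S)$, and put $m=h(K)$. Again $m\ge1$.

If an element of $G$ has nonzero exponent in $\gamma$, its centralizer injects into the quotient $\langle\gamma,s\rangle$. A torus whose fundamental group maps into such a centralizer is either rationally null-homologous or has a nonzero $T$-component. Hence the fundamental group of each torus $C$ of $(J,I)$ maps into $\ZZ^2\times\langle s\rangle$. Choose a path from $C$ to the base point. Projection to $\ZZ^2$ then identifies $\pi_1(C)$ with a lattice of index $h(C)$, and Proposition \ref{covers} applies.

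Let $\Gamma$ be a lattice whose orbit under $\Phi$ has $e$ elements, and consider the cover with fundamental group $(\Gamma\rtimes\langle\gamma^e\rangle)\times\langle s\rangle$. The element $s$ acts trivially on its fiber, and as a $\ZZ^2$-set the fiber is $\coprod_{j<e}\ZZ^2/\Phi^j\Gamma$. By $(*)$, the product $\prod_{j<e}P_{\Phi^j\Gamma}$ is a monic polynomial of degree $em$ with an odd value at $t=1$.

For $\Gamma=n\ZZ^2$ we have $e=1$, so each $P_n$ is monic of degree $m$ and $P_n(1)$ is odd. The lattices of index $p$ in $n\ZZ^2$ form a union of orbits, so each $H_{n,p}$ is a polynomial. This contradicts Corollary \ref{even} and completes the proof of Theorem \ref{main}.\qed

\begin{cor}\label{minimizers}
Let $G$ be the fundamental group of an orientable $T^2$-bundle over $T^2$. Every minimizer of $\chi$ on $\M(G)$ has torsion canonical class, and every minimizer of $\chi+\sigma$ is obtained from such a manifold by blowing up. If $G=\ZZ^4$, every minimizer of $\chi$ has $K=0$ and the same Seiberg--Witten invariants as $T^4$.
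\end{cor}

\begin{proof}
The group $G$ has subgroups of arbitrarily large finite index, all with $b_1\le4$. Since $\chi\pm\sigma\ge2-2b_1$ and $\chi\pm\sigma$ is multiplicative in covers, $\chi\ge|\sigma|$ on $\M(G)$. The bundle is symplectic \cite{Ge}, so both minima are zero. A manifold in $\M(G)$ with $\chi=0$ is aspherical \cite[Theorem 8.1]{Hil}, and Theorem \ref{main} applies.

If $\chi+\sigma=0$, pass to the minimal model, which has the same value of $\chi+\sigma$. It is not ruled, so $0\le K^2=-\chi$ by \cite{T2,Liu}, and hence $\chi=0$.

When $G=\ZZ^4$ and $\chi=0$, the group $H_2(M;\ZZ)$ is torsion free, so $K=0$. Then (A) and (B) show that $\Gr(A)=0$ for $A\ne0$.
\end{proof}

\section{Minimizers for free abelian groups of larger rank}

Baldridge and Kirk made their small manifolds by summing along tori in the product of a circle and a fibered 3-manifold. We use the same product, but sum along its fiber and take the monodromy in the Torelli group.

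\begin{thm}\label{many}
Let $g\ge4$ and $g\not\equiv2\pmod4$. There are infinitely many minimizers of $\chi$ on $\M(\ZZ^{2g})$ which have the intersection form of $S_g$ and are pairwise not homotopy equivalent.
\end{thm}

\begin{proof}
Recall from \cite[Proposition 16]{BK} that $\pi_1(S_g)=\ZZ^{2g}$, $\chi(S_g)=2g^2-5g+3$ and $\sigma(S_g)=1-g$.

Let $\Sigma$ be a Riemann surface of genus $g-1$ and put $H=H_1(\Sigma;\ZZ)$. The unordered pairs containing a fixed point form a copy of $\Sigma$ of square 1 in $S_{g-1}$, and the inclusion induces the abelianization $\pi_1(\Sigma)\to H$. Blow up a point of this curve to get $\Sigma\subset Y$ with square zero. The exceptional sphere meets $\Sigma$ once, so the meridian is trivial and $\pi_1(Y-\Sigma)=H$.

Let $a_1,b_1,\dots,a_{g-1},b_{g-1}$ be a standard basis of $H$. Take two disjoint curves in the class $a_2$ which cobound a genus one subsurface carrying $a_1$ and $b_1$. Let $f$ be the product of opposite Dehn twists along them. It acts trivially on $H$ and fixes a disk outside the subsurface. Let $N_k$ be the mapping torus of $f^k$. Then $N_k\times S^1$ is a $\Sigma$-bundle over $T^2$ with a section of square zero, and it has a symplectic form for which the fibers are symplectic \cite{Th}. Form the symplectic sum \cite{Go2}
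$$M_k=Y\,\#_\Sigma\,(N_k\times S^1).$$

By van Kampen's theorem, $\pi_1(M_k)$ is the quotient of $\pi_1(N_k\times S^1)$ by the commutator subgroup of $\pi_1(\Sigma)$. This is $H\oplus\ZZ^2=\ZZ^{2g}$. Moreover
$$\chi(M_k)=\chi(S_{g-1})+1+4(g-2)=\chi(S_g),\qquad \sigma(M_k)=\sigma(S_{g-1})-1=\sigma(S_g).$$
So $M_k$ is a minimizer by \cite[Corollary 17]{BK}. The section and the exceptional sphere glue to a torus of square $-1$. Hence $M_k$ and $S_g$ have odd indefinite intersection forms of the same rank and signature, and these are isomorphic.

To tell the $M_k$ apart, consider the image $\xi_k$ of the fundamental class in $H_4(\ZZ^{2g})=\Lambda^4\ZZ^{2g}$. It is a homotopy invariant up to sign and change of basis. Let $a_g$ be the class of the circle in $N_k$ traced out by a point of the fixed disk, and let $b_g$ be the class of the factor $S^1$. Put $\theta=\sum_{i<g}a_i\wedge b_i$ and $\Theta=\theta+a_g\wedge b_g$.

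The image of $[Y]$ is $\frac12\theta^2$, because $\Sigma\times\Sigma\to S_{g-1}$ has degree two. The image of $[N_k]$ is $\theta\wedge a_g$ plus the value of the Johnson homomorphism on $f^k$, which is $\pm k\,a_1\wedge b_1\wedge a_2$ \cite{Jo,CF}. The sum $M_k$ is bordant over $T^{2g}$ to the disjoint union of its two summands. Therefore
$$\xi_k=\tfrac12\Theta^2\pm k\,a_1\wedge b_1\wedge a_2\wedge b_g .$$

For a prime $q$, say that $\xi\in\Lambda^4\ZZ^{2g}$ is {\em special modulo $q$} if, over $\FF_q$, for every nonzero covector $u$ there is a nonzero vector $v$ with $v\wedge\iota_u\xi=0$. If $q$ divides $k$, then $\iota_u\xi_k=\iota_u\Theta\wedge\Theta$ modulo $q$, and $v=\iota_u\Theta$ shows that $\xi_k$ is special.

If $q$ does not divide $k$, let $u$ be the coordinate dual to $b_g$. Up to sign, $\iota_u\xi_k=\theta\wedge a_g\pm k\,a_1\wedge b_1\wedge a_2$. Suppose that $v=v_0+\lambda a_g+\nu b_g$, with $v_0\in H\otimes\FF_q$, has zero wedge product with this. The terms containing $b_g$ give $\nu=0$. Those containing $a_g$ give
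$$v_0\wedge\theta=\pm\lambda k\,a_1\wedge b_1\wedge a_2 .$$
Since $g-1\ge3$, the left side involves at least two basis monomials unless $v_0=0$. So $v_0=0$ and $\lambda=0$, and $\xi_k$ is not special.

Thus the homotopy type of $M_k$ determines the set of primes dividing $k$. The manifolds $M_k$ with $k$ prime are the required examples.
\end{proof}

\section{Some final remarks}

Theorem \ref{main} does not decide whether there is an exotic symplectic 4-torus. It shows that such a manifold would have $K=0$ and the same Seiberg--Witten invariants as $T^4$, and so would all of its finite covers. For the groups of Corollary \ref{minimizers}, uniqueness of minimizers is now reduced to the smooth classification of symplectic 4-manifolds with torsion canonical class.

For $\ZZ^2$ our method stops at the second alternative of Corollary \ref{z2}. The fundamental group of a torus in a spherical class does not map onto a lattice, so Proposition \ref{covers} says nothing about it.

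\begin{quest}
Can a minimizer of $\chi$ on $\M(\ZZ^2)$ have a nonzero spherical canonical class?
\end{quest}

A negative answer would prove the conjecture of Baldridge and Kirk for $\ZZ^2$.

The examples of Theorem \ref{many} are distinguished by their homotopy types, and the construction needs $g\ge4$. We do not claim that they contradict the weaker form of the conjecture, also suggested in \cite{BK}, which uses the intersection form over $\ZZ[G]$. The case of $\ZZ^6$ is left open as well.

\begin{quest}
Is there a group $G$ for which two minimizers of $\chi$ on $\M(G)$ are homeomorphic but not diffeomorphic?
\end{quest}

\end{document}
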